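\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\title[Critical mass blow-up inside a domain]{Classification of the critical
mass blow-up for the Schr\"odinger equation inside a plane domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\nl}[1]{\|#1\|_{H^1_\la}}
\newcommand{\nd}[1]{\|#1\|_{H^{-1}_\la}}
\newcommand{\scp}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{abstract}
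We consider the focusing cubic Schr\"odinger equation with Dirichlet
conditions on an arbitrary open subset of the plane. We classify the
finite energy solutions of critical mass that blow up in finite time at
an interior point. Each of them is exponentially close in $H^1$ to an
explicit pseudo-conformal solution, which determines it uniquely, and
every such profile occurs. In particular the blow-up rate is exactly
$(T-t)^{-1}$, as predicted by Banica. At a boundary point we improve her
lower bound on the rate by a logarithm. Outside a convex obstacle we
exclude blow-up at the boundary, so that the classification is complete
there.
\end{abstract}

\maketitle

\section{Introduction}

We start from the situation on the whole plane. The equation
$i\partial_tu+\Delta u+|u|^2u=0$ conserves the mass $\|u\|_2^2$ and the
energy
$$E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4 .$$
Let $Q$ be the positive radial decaying solution of $\Delta Q+Q^3=Q$,
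which is unique \cite{Kw}. It is decreasing, $\log Q(x)\sim-|x|$ at
infinity, and
$$M:=\|Q\|_2^2=\|\nabla Q\|_2^2=\tfrac12\|Q\|_4^4 .$$
By Weinstein's inequality \cite{We83},
$E(f)\geq\frac12(1-\|f\|_2^2/M)\|\nabla f\|_2^2$, so $H^1$ solutions of
mass less than $M$ are global. At the critical mass $M$ there are explicit
solutions that blow up at a given time $T$ and point $x_0$. Writing
$\tau=T-t$, they are
$$S_\bp(t,x)=\frac1{\mu\tau}\,
Q\Big(\frac{x-x_0+2\tau\xi_0}{\mu\tau}\Big)
\exp\Big(i\theta_0+\frac{i}{\mu^2\tau}-\frac{i|x-x_0|^2}{4\tau}\Big),$$
where $\bp=(\mu,\xi_0,\theta_0)\in(0,\infty)\times\R^2\times\R/2\pi\mathbb Z$.
Merle \cite{Me} proved that no other $H^1$ solution of mass $M$ blows up
in finite time. His proof uses the exact virial identity.

\medskip

Now let $\Omega\subset\R^2$ be open, and consider
$$(S_\Omega)\qquad\left\{\begin{array}{l}
i\partial_tu+\Delta u+|u|^2u=0,\\
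u_{|\partial\Omega}=0.
\end{array}\right.$$
For data in $H^1_0(\Omega)$ there is a maximal solution, continuous with
values in $H^1_0(\Omega)$ and unique among solutions locally bounded in
that space. It conserves mass and energy, and if its maximal time $T$ is
finite then $\|\nabla u(t)\|_2\to\infty$ as $t\to T$ (\cite{Vl},
\cite{OO}, \cite[Theorem 3.6.1]{Ca}). For $x_0\in\Omega$, we denote by
$\psi\in C_0^\infty(\Omega)$ a function with values in $[0,1]$ that
equals $1$ near $x_0$. Two results are known at the critical mass.

\begin{theorem}[Burq--G\'erard--Tzvetkov \cite{BGT}]
Suppose that $\Omega$ is smooth and bounded, $x_0\in\Omega$, $\xi_0=0$ and
$\mu$ is large. Then $(S_\Omega)$ has a solution of mass $M$ such that
$\|u(t)-\psi S_\bp(t)\|_{H^2}\le Ce^{-c/(T-t)}$ for $t<T$ close to $T$.
\end{theorem}

\begin{theorem}[Banica \cite{Ba}]\label{ban}
Suppose that $\Omega$ is smooth and bounded, and that $u$ has mass $M$ and
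blows up at a finite time $T$. Then $u$ concentrates at one point of
$\overline\Omega$ and $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$. If this point
is on $\partial\Omega$, then $(T-t)\|\nabla u(t)\|_2\to\infty$.
\end{theorem}

Banica also treated unbounded domains, assuming concentration at one
point, and excluded blow-up on the boundary of a half-plane and at the
vertex of a sector. She predicted that the rate is always $(T-t)^{-1}$,
that the profile is always one of the $S_\bp$ up to an exponentially small
error in $H^1$, and that blow-up at the boundary never occurs.

Later work on domains has constructed solutions of larger mass, in the
log-log regime \cite{PR} or with several blow-up points \cite{Go}; see the
account in \cite{GL}. The closest classification result is that of
Rapha\"el and Szeftel \cite{RS}, for an inhomogeneous nonlinearity on
$\R^2$. Uniqueness of pseudo-conformal bubbles on the whole space is also
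proved in \cite{SZ,CSZ}, within classes of solutions assumed to approach
the profile. On the torus, concentration in infinite time at the critical
mass was recently constructed in \cite{Ch}. As far as we know, no upper
bound on the rate, and no classification, was available in the setting of
Theorem \ref{ban}.

\medskip

Our main result proves the first two predictions at every interior point,
and adds uniqueness. It requires neither boundedness nor regularity of
$\Omega$.

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be open. Let $u\in C([0,T),H^1_0(\Omega))$ be a
solution of $(S_\Omega)$ of mass $M$ that blows up at the finite time $T$.
Then $|u(t)|^2\rightharpoonup M\delta_{x_0}$ as $t\to T$, for some
$x_0\in\overline\Omega$.

i) If $x_0\in\Omega$, there are a unique $\bp$ and constants $c,C>0$ such
that, for $t$ close to $T$,
\begin{equation}\label{expo}
\|u(t)-\psi S_\bp(t)\|_{H^1}\le Ce^{-c/(T-t)} .
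\end{equation}
In particular
$$\lim_{t\to T}(T-t)\|\nabla u(t)\|_2=\frac{\|Q\|_2}{\mu},\qquad
E(u)=\frac{\mu^2}8\big\||x|Q\big\|_2^2+\frac M2|\xi_0|^2 .$$

ii) Conversely, for every $T$, $x_0\in\Omega$ and $\bp$, there is exactly
one solution of $(S_\Omega)$, defined for $t<T$ close to $T$, such that
$\|u(t)-\psi S_\bp(t)\|_2\to0$. It has mass $M$ and satisfies
\eqref{expo}.

iii) If $x_0\in\partial\Omega$ and
$\liminf_{r\to0}r^{-2}|B(x_0,r)\setminus\Omega|>0$, as is the case for a
Lipschitz domain, then
$$\liminf_{t\to T}\frac{T-t}{|\log(T-t)|}\,\|\nabla u(t)\|_2
\ge\frac{M}{\sqrt{8E(u)}} .$$
\end{theorem}

Under a sign condition, the argument of \cite{Me,Ba} excludes the third
case. Here $\nu$ is the normal pointing out of $\Omega$.

\begin{theorem}\label{obst}
Let $\Omega$ be a smooth domain with compact boundary, and let
$x_0\in\partial\Omega$ satisfy $(x-x_0)\cdot\nu(x)\le0$ on
$\partial\Omega$. Then no solution of mass $M$ blows up at $x_0$ in finite
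time.
\end{theorem}

\begin{corollary}
The solutions of Theorem \ref{main} ii) are the only solutions of mass $M$
that blow up in finite time in each of the following cases:

i) $\Omega$ is the exterior of a smooth bounded convex obstacle;

ii) $\Omega$ and $u$ are invariant under a nontrivial rotation about a
point of $\Omega$.

\noindent In particular, a radial solution of mass $M$ that blows up in a
disc is determined, up to a constant phase, by its blow-up time and its
energy.
\end{corollary}

Indeed, in the first case Theorem \ref{obst} applies at every boundary
point. In the second, $x_0$ must be the center of the rotation, and
$\xi_0=0$.

\begin{remark}
We do not settle Banica's third prediction. Whether blow-up can occur at
the boundary of a general bounded domain remains open.
\end{remark}

The obstacle to Theorem \ref{main} i) is the radiation reflected by the
boundary. Waves of frequency much larger than $(T-t)^{-1}$ could carry a
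fixed part of the energy with a vanishing mass, and return to the soliton
again and again. For such waves, the error in a localized virial identity
is as large as the main term.

We exclude them by means of the time correlation
$$W_h(t)=\Im\int v(t+h)\,\overline{v(t)}\,dx,$$
where $v$ is $u$ multiplied by a suitable phase depending only on time.
The quantity $-W_h/2h$ measures the energy below the frequency $h^{-1/2}$,
and its time derivative is cubic in $v(t+h)-v(t)$. An average over $h$
then shows that no energy escapes to high frequencies. This step is the
main novelty; it is in the spirit of the energy flux estimates for the
Euler equation \cite{CET}. The other tools have known sources. The
Cauchy-Schwarz inequality is Banica's. The local virial estimate is
modelled on the dispersive estimate of \cite{RS}. The use of the polynomial
growth of the linearized flow comes from \cite{We85,BW}, and the last step
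of the uniqueness proof is the Yudovich argument of \cite{Vl,OO}.

In \S2 we collect facts valid on any domain. In \S3 we obtain the rate and
the profile up to $O((T-t)^\infty)$. The proof of Theorem \ref{main} i)
and ii) is completed in \S4, and the boundary is treated in \S5. The
Appendix contains what we need about the linearized operator.

\section{Preliminaries on general domains}

Functions of $H^1_0(\Omega)$ are extended by zero. We write
$\scp fg=\Re\int f\bar g$, $j(f)=\Im(\bar f\nabla f)$ and
$$\nl f^2=\|\nabla f\|_2^2+\la^{-2}\|f\|_2^2 .$$
The dual norm on $H^{-1}(\Omega)$ is $\nd\cdot$. We use freely the
inequalities
$$\|f\|_n\ls\|f\|_2^{2/n}\|\nabla f\|_2^{1-2/n}\quad(2\le n\le6),\qquad
\|f\|_n\ls\sqrt n\,\|f\|_{H^1}\quad(2\le n<\infty),$$
whose constants do not depend on $n$. For a solution $u$ as in Theorem
\ref{main} we set $E=E(u)$, $\rho=|u|^2$ and $j=j(u)$. All estimates are
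for $t$ close to $T$, with constants that may depend on $u$.

\subsection{Phases and a Cauchy-Schwarz inequality}
For a real Lipschitz function $\varphi$,
\begin{equation}\label{phase}
E(e^{-i\varphi}f)=E(f)-\int\nabla\varphi\cdot j(f)
+\frac12\int|\nabla\varphi|^2|f|^2 .
\end{equation}
If $\|f\|_2^2\le M$, this is nonnegative for every real multiple of
$\varphi$. Hence, as observed in \cite{Ba},
\begin{equation}\label{CS}
\Big|\int\nabla\varphi\cdot j(f)\Big|^2\le2E(f)\int|\nabla\varphi|^2|f|^2 .
\end{equation}
If $\varphi$ is also bounded, then
\begin{equation}\label{mass}
\frac d{dt}\int\varphi\rho=2\int\nabla\varphi\cdot j .
\end{equation}

\subsection{Concentration at one point}
Let $\cQ$ be the set of functions
$G=e^{i\theta}\la^{-1}Q((\cdot-y)/\la)$. They are the functions of mass
$M$ and zero energy. We call $\la$ the scale of $G$ and $y$ its center.
For $G_1,G_2\in\cQ$ close in $L^2$, the distance $\|G_1-G_2\|_2$ is
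comparable to
$|e^{i\theta_1}-e^{i\theta_2}|+(|\la_1-\la_2|+|y_1-y_2|)/\la_1$. It
therefore controls $\la_1\|\nabla(G_1-G_2)\|_2$ and
$\la_1^2\|\Delta(G_1-G_2)\|_2$. The following standard lemma is proved in
the Appendix.

\begin{lemma}\label{coer}
Suppose that $\|f\|_2^2\le M$ and that $\la\nl{f-G_0}$ is small enough,
for some $G_0\in\cQ$ of scale $\la$. If $G\in\cQ$ is closest to $f$ in
$L^2$, then
$$E(f)\approx\nl{f-G}^2+\la^{-2}(M-\|f\|_2^2).$$
\end{lemma}

Weinstein's concentration lemma \cite{We86} states that functions of mass
$M$, with bounded energy and gradient tending to infinity, approach $\cQ$
in $H^1$ after rescaling. Thus Lemma \ref{coer} applies to $u(t)$, and
\begin{equation}\label{crude}
u(t)=G(t)+w(t),\qquad G(t)\in\cQ,\qquad\nl{w}\ls1,\qquad
\la\|\nabla u\|_2\to\sqrt M .
\end{equation}

\begin{lemma}\label{conc}
The center $y(t)$ converges to some $x_0\in\overline\Omega$, and
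$\rho\rightharpoonup M\delta_{x_0}$. Moreover
$$\la\ls\tau,\qquad|y-x_0|\le\sqrt{8E/M}\;\tau+C\la .$$
\end{lemma}

\begin{proof}
Let $|\varphi|\le1$ and $|\nabla\varphi|\le1$. By \eqref{CS}--\eqref{crude},
$$\Big|\frac d{dt}\int\varphi\rho\Big|\le\sqrt{8EM},\qquad
\int\varphi\rho=M\varphi(y)+O(\la),$$
uniformly in $\varphi$. The choices $\varphi=\min(|\cdot-y(t')|,1)$ show
that $y$ is Cauchy at $T$, which gives the first two claims. The choice
$\varphi=\min(|\cdot-x_0|,1)$ gives
$\int\varphi\rho\le\sqrt{8EM}\,\tau$, hence the bound on $y-x_0$. Finally
$\int\varphi\rho\gtrsim\la$, because a fixed part of the mass of $G$ lies
outside any disc of radius $\la$.
\end{proof}

\subsection{The virial identity}
Let $f\in C(I,H^1_0)$ solve $i\partial_tf+\Delta f=g\in C(I,L^2)$. Let
$a(t,\cdot)\in C_0^\infty(\Omega)$ be real and $C^1$ in time. Mollifying
$f$ near the support of $a$ and integrating by parts, we get
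\begin{equation}\label{vir}
\begin{split}
\frac d{dt}\int\nabla a\cdot j(f)={}&\int\nabla\partial_ta\cdot j(f)
+2\int D^2a(\nabla f,\nabla\bar f)-\frac12\int\Delta^2a\,|f|^2\\
&+\scp g{2\nabla a\cdot\nabla f+f\Delta a}.
\end{split}
\end{equation}
The last term vanishes if $g$ is a real multiple of $f$. It equals
$-\frac12\int\Delta a\,|f|^4$ if $g=-|f|^2f$.

\section{The blow-up rate at an interior point}

In this section $x_0=0\in\Omega$.

\subsection{Modulation}
Set
$$\omega(t)=\frac1{2M}\int\rho^2,\qquad v=e^{-i\int_0^t\omega}\,u,
\qquad\text{so that}\qquad i\partial_tv+\Delta v=(\omega-\rho)v .$$
From now on $G$, $w$, $\la$ and $y$ refer to the following decomposition.

\begin{lemma}\label{mod}
We can write $v=G+w$ with $\nl w\ls1$, where $G\in\cQ$ has $C^1$
parameters satisfying $|\la'|+|y'|+\la|\theta'|\ls1$. Moreover, in
$\Omega$,
\begin{equation}\label{eqv}
i\partial_tv=-\Delta w+F,\qquad\|F\|_2\ls\la^{-1},\qquad
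\nd{\partial_tv}\ls1 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\Phi_1,\dots,\Phi_4\in C_0^\infty(\R^2)$ whose matrix of scalar
products with $iQ$, $Q+x\cdot\nabla Q$, $\partial_1Q$, $\partial_2Q$ is
invertible. We require $w$ to be orthogonal to the four functions
$e^{i\theta}\la^{-1}\Phi_m((\cdot-y)/\la)$, which are supported in
$\Omega$. By \eqref{crude} and the implicit function theorem, this defines
$C^1$ parameters, and moves $G$ by $O(\la)$ in $L^2$. So $\nl w\ls1$ still
holds, and $\|w\|_n\ls\la^{2/n}$ for $2\le n\le6$. In particular
$\omega=\la^{-2}+O(\la^{-1})$. The equation of $Q$ gives \eqref{eqv} with
$$F=\la^{-2}w+(\omega-\la^{-2})v-(|v|^2v-|G|^2G).$$
Differentiating the orthogonality conditions, and using
$\nd{\partial_tv}\ls1$ and $\|w\|_2\ls\la$, we find
$|\theta'|+(|\la'|+|y'|)/\la\ls\la^{-1}$.
\end{proof}

\subsection{A localized virial}
Fix an integer $k\ge10$. Put $\Lambda=\log(1/\la)$ and $R=K\la\Lambda$,
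where the constant $K=K(k)$ is chosen below. Let $\Psi$ be smooth and
radial, with $0\le D^2\Psi\le I$, equal to $|x|^2/2$ for $|x|\le1$, and
affine in $|x|$ for $|x|\ge2$. Define
$$z=\frac1M\int\psi\,x\,\rho,\qquad\xi=\frac{z'}2,\qquad
a=\psi R^2\,\Psi\Big(\frac{x-z}R\Big),$$
$$V=2\int a\rho,\qquad p=\int\nabla a\cdot(j-\xi\rho),\qquad
\ell=\sqrt V,\qquad q=\frac{2p}\ell,\qquad\kappa=\frac pV .$$
We have $|\nabla a|\ls\min(|x-z|,R)$. Lemma \ref{mod}, \eqref{CS} and
\eqref{mass} give
$$z=y+O(\la),\qquad\ell\approx\la,\qquad|\xi|+|q|+\la|\kappa|\ls1 .$$
Hence, with $Y=1+|x-z|/\la$, the phase $\phi=\xi\cdot(x-z)+\kappa a$
satisfies
\begin{equation}\label{phi}
|\phi|\ls\la Y^2,\qquad|\nabla\phi|\ls\min(Y,\Lambda),\qquad
|D^2\phi|\ls\la^{-1}.
\end{equation}
It follows that $\nl{e^{-i\phi}v-G}\ls1$. Let $\hat G\in\cQ$ be closest to
$e^{-i\phi}v$ in $L^2$, so that $\|\hat G-G\|_2\ls\la$, and set
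$$\cE=E(e^{-i\phi}v),\qquad\cE_k=\cE+\la^k,\qquad
D=\|e^{-i\phi}v-\hat G\|_2^2 .$$
Thus $\cE$ is the energy left once the velocity and the contraction of the
soliton are removed. By Lemma \ref{coer}, \eqref{phase} and \eqref{CS},
\begin{equation}\label{fine}
\la^{-2}D\le\nl{e^{-i\phi}v-\hat G}^2\approx\cE\ls1 .
\end{equation}

Let $\cO=\{|x-z|\ge R/2\}$. The scale of $\hat G$ is $\la(1+o(1))$ and its
center is $y+o(\la)$. So we can fix $K$ such that
$\int_\cO Y^2(|\hat G|^2+|\nabla\hat G|^2)\le\la^{k+4}$ for $t$ close to
$T$. Then \eqref{phi} and \eqref{fine} give
\begin{equation}\label{far}
\int_\cO\rho\ls D+\la^{k+4},\qquad
\int_\cO(\rho+\rho^2)\ls\la^2\cE_k,\qquad
\int_\cO|\nabla u|^2\ls\cE_k,\qquad\int_\cO|j|\ls\la\cE_k .
\end{equation}

\begin{prop}\label{ode}
Let $H=E-\frac M2|\xi|^2$. Then
\begin{equation}\label{odes}
|\xi'|\ls\cE_k,\qquad\ell'=q+O(R\cE_k),\qquad
\cE=H-\frac{q^2}8+O(R\cE_k),
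\end{equation}
and there are $c,C>0$ such that
\begin{equation}\label{mono}
q'\ge c\,\la^{-3}D-C\Lambda\,\cE_k .
\end{equation}
\end{prop}

\begin{proof}
We have $M\xi_m=\int\nabla(\psi x_m)\cdot j$, and $D^2(\psi x_m)$ vanishes
outside $\cO$. So \eqref{vir} and \eqref{far} give the bound on $\xi'$.

The function $b=\partial_ta+2\xi\cdot\nabla a$ also vanishes outside
$\cO$. Since $|R'|\ls\Lambda$, it satisfies $|b|+|\nabla b|\ls\Lambda$. By
\eqref{mass}, $V'=4p+2\int b\rho$, and the formula for $\ell'$ follows.

Put $\tilde v=e^{-i\xi\cdot(x-z)}v$, so that $j(\tilde v)=j-\xi\rho$.
Since $\int j=M\xi+O(\la\cE_k)$, we have $E(\tilde v)=H+O(\la\cE_k)$. Let
$\chi$ be a cut-off at scale $R$ with values in $[0,1]$, equal to $1$
outside $\cO$ and supported in $|x-z|\le R$. Outside $\cO$ we have
$|\nabla a|^2=2a$, and on $\cO$ we have $|a|+|\nabla a|\ls R$. Applying
\eqref{phase} with $\varphi=\kappa a$, we get
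\begin{equation}\label{loc}
E(\chi e^{-i\phi}v)=E(\chi\tilde v)-\kappa p+\frac{\kappa^2V}2+O(R\cE_k)
=E(\chi\tilde v)-\frac{q^2}8+O(R\cE_k).
\end{equation}
The same formula holds with $1$ in place of $\chi$, which completes
\eqref{odes}.

Next, \eqref{vir} and \eqref{mass} give
$$p'=\int\Big(2D^2a(\nabla\tilde v,\nabla\bar{\tilde v})
-\frac12\Delta a\,\rho^2-\frac12\Delta^2a\,\rho\Big)
+\int\nabla b\cdot j(\tilde v)-\xi'\cdot\int\rho\nabla a .$$
The last two terms are $O(R\cE_k)$. We also have
$$D^2a\ge(\chi^2-CR\,\mathbf 1_\cO)I,\qquad
|\Delta a-2|\ls\mathbf 1_\cO,\qquad|\Delta^2a|\ls R^{-2}\mathbf 1_\cO,$$
and $\int\chi^2|\nabla\tilde v|^2=\int|\nabla(\chi\tilde v)|^2
+\int\rho\,\chi\Delta\chi$. With $f=\chi e^{-i\phi}v$, \eqref{loc}
therefore yields
$$p'-\frac{q^2}2\ge4E(f)-CR^{-2}\int_\cO\rho-CR\cE_k .$$
Lemma \ref{coer} applies to $f$, and
$\|e^{-i\phi}v-f\|_2^2\le\int(1-\chi^2)\rho=M-\|f\|_2^2$. Hence
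$E(f)\gtrsim\la^{-2}D$. As $R/\la\to\infty$, the first bound in
\eqref{far} gives
$$p'-q^2/2\ge c\la^{-2}D-CR\cE_k .$$
This proves \eqref{mono}, because
$q'=\frac2\ell(p'-q^2/2)+O(\Lambda\cE_k)$.
\end{proof}

\subsection{No energy escapes to high frequencies}

\begin{prop}\label{key}
We have $\liminf_{t\to T}\cE(t)=0$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$ and a time $t_0$ close to $T$, and put
$\tau_0=T-t_0$. Implicit constants do not depend on $\eta$, $t_0$ or the
parameter $h$ below. Set
$$J(t)=\la(t_0)^{-2}+\int_{t_0}^t\la^{-3}.$$
Since $|\la'|\ls1$, we have $\la^{-2}\ls J$. In particular $J\to\infty$
and $\Lambda\ls\log J$. For small $h>0$, define $t_h$ by
$hJ(t_h)=\eta$. Then $t_h\to T$ as $h\to0$, and
\begin{equation}\label{clock}
\int_{t_0}^{t_h}(1+h\la^{-3})\,dt\le\tau_0+\eta,\qquad
h\ls\eta\la(t)^2\quad\text{for }t_0\le t\le t_h .
\end{equation}
For such $t$, we have $t+h<T$ by Lemma \ref{conc}, and $\la$ is comparable
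to $\la(t)$ on $[t,t+h]$.

For $0<s\le h$, a subscript $+$ means evaluation at time $t+s$, and
$\delta_s=v_+-v$. By Lemma \ref{mod}, $\nl{G_+-G}\ls s\la^{-2}\ls\eta$.
Hence
\begin{equation}\label{delta}
\nl{\delta_s}\ls1,\qquad\nd{\delta_s}\ls s,\qquad\|\delta_s\|_2^2\ls s,
\end{equation}
where the third bound follows from the first two. We shall use
$$|v|+|v_+|\ls|G|+|w|+|\delta_s|,\qquad
\|w\|_n+\|\delta_s\|_n\ls\la^{2/n}\quad(2\le n\le6).$$

\smallskip\noindent\emph{Step 1: two identities.}
Let $W_s(t)=\Im\int v_+\bar v$. The equation of $v$ gives
\begin{align*}
\partial_tW_s&=\int(\rho_+-\rho-\omega_++\omega)\,\Re(v_+\bar v),\\
\partial_sW_s&=-\scp{\nabla v_+}{\nabla v}
+\int(\rho_+-\omega_+)\,\Re(v_+\bar v).
\end{align*}
We insert $2\Re(v_+\bar v)=\rho_++\rho-|\delta_s|^2$ and the same identity
for the gradients. Since $\int\rho^2=2M\omega$ and
$\|\nabla v\|_2^2=2E+\frac12\int\rho^2$, we obtain
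\begin{align}
2\partial_tW_s&=(\omega_+-\omega)\|\delta_s\|_2^2
-\int(\rho_+-\rho)|\delta_s|^2,\label{Wt}\\
2\partial_sW_s&=-4E+\|\nabla\delta_s\|_2^2+\int(\omega_+-\rho_+)|\delta_s|^2
-\frac12\int(\rho_+-\rho)^2 .\label{Ws}
\end{align}
The two integrals in \eqref{Ws} are $O(s\la^{-2}+\la^2)$. As $W_0=0$, it
follows that
\begin{equation}\label{Wh}
\frac{2W_h(t)}h=-4E+\frac1h\int_0^h\|\nabla\delta_s(t)\|_2^2\,ds
+O(\eta+\tau_0).
\end{equation}

\smallskip\noindent\emph{Step 2: the flux.}
In this step and the next, $s=h$ and $\delta=\delta_h$. Expanding
$\int\rho_+^2-\int\rho^2$, we find
\begin{equation}\label{om}
|\omega_+-\omega|\ls|\scp{\psi|G|^2G}\delta|+1\ls h\la^{-3}+1 .
\end{equation}
Indeed $\nl{\psi|G|^2G}\ls\la^{-3}$. The other terms are bounded by an
exponentially small tail and by
$\int|G|^2(|w|^2+|\delta|^2)+\int(|w|^4+|\delta|^4)\ls1$.

Introduce
$$r=(\la^2+|x-y|^2)^{1/2},\qquad\beta=(\la/r)^{3/2},\qquad
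\Gamma=\la^{-1}\|\beta\nabla\delta\|_2^2 .$$
Then $|G|\ls\la^{-1}\beta^3$, and both $\nl{\beta\delta}^2$ and
$\nl{\beta^2\delta}^2$ are $O(\la\Gamma+h\la^{-2})$. Since
$\|\beta\delta\|_2^2=\scp\delta{\beta^2\delta}\ls h\nl{\beta^2\delta}$, we
get
$$\int|G||\delta|^3\ls\la^{-1}\|\beta\delta\|_2^2\,
\|\nabla(\beta\delta)\|_2\ls h(\Gamma+h\la^{-3}).$$
Next take $n=\log(1/h)$. By H\"older's inequality,
$$\int|w||\delta|^3\le\|w\|_n\|\delta\|_{3n/(n-1)}^3
\ls\sqrt n\,\|\delta\|_2^{2-2/n}\ls\sqrt n\,(\|\delta\|_2^2+h^2).$$
For the last bound, treat separately the cases $\|\delta\|_2\ge h$ and
$\|\delta\|_2<h$. Finally $\int|\delta|^4\ls h$. So \eqref{Wt} gives
\begin{equation}\label{flux}
\frac{|\partial_tW_h|}h\ls1+h\la^{-3}+\Gamma
+\frac{\log(1/h)}h\,\|\delta\|_2^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: local smoothing for $\delta$.}
We have $i\partial_t\delta+\Delta\delta=\omega\delta+g$, with
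$$|g|\ls|\omega_+-\omega||v_+|+(|G|^2+|w|^2+|\delta|^2)|\delta| .$$
We apply \eqref{vir} to $\delta$ with the Morawetz weight $a_1=\psi r$.
Since $D^2r\ge\la^2r^{-3}I$, this weight satisfies
$$D^2a_1\ge(\la^{-1}\beta^2-C)I,\quad|\nabla a_1|\ls1,\quad
|\Delta a_1|+|\nabla\partial_ta_1|\ls\la^{-1},\quad
|\Delta^2a_1|\ls\la^{-3}.$$
By \eqref{delta} and \eqref{om},
$$\int|g|\big(|\nabla\delta|+\la^{-1}|\delta|\big)
\ls1+h\la^{-3}+(h\la^{-3}\Gamma)^{1/2},$$
the last term coming from $\int|G|^2|\delta||\nabla\delta|$. The terms
with $\nabla\partial_ta_1$ and $\Delta^2a_1$ are $O(1)$ and $O(h\la^{-3})$
respectively. Therefore
$$\frac d{dt}\int\nabla a_1\cdot j(\delta)\ge\Gamma-C(1+h\la^{-3}).$$
The integral on the left is $O(\sqrt h)$. By \eqref{clock},
\begin{equation}\label{smooth}
\int_{t_0}^{t_h}\Gamma\,dt\ls\tau_0+\eta+\sqrt h .
\end{equation}

\smallskip\noindent\emph{Step 4: the choice of $h$.}
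Let $A(h)=\int_{t_0}^{t_h}\|\delta_h\|_2^2\,dt$. We claim that there is a
sequence $h\to0$ along which
\begin{equation}\label{good}
\frac{(D+\la^3)(t_h)}h+\frac{\log(1/h)}h\,A(h)\longrightarrow0 .
\end{equation}
The measure $dh/(h\log(1/h))$ has infinite mass near $0$. So it suffices
to show that both terms are integrable near $0$ for this measure.

By \eqref{mono}, $(D+\la^3)J'\le Cq'+C\log J$. Since $q$ is bounded and
$1/\log J$ is bounded and monotone, an integration by parts gives
$$\int_{t_0}^T(D+\la^3)\frac{J'}{\log J}\,dt<\infty .$$
The change of variable $h=\eta/J$ proves the integrability of the first
term.

For the second term we must show that $\int_0A(h)h^{-2}dh<\infty$. Put
$w_0=v-\psi G\in H^1_0(\Omega)$. By Lemma \ref{mod},
$\|\partial_tG\|_2\ls\la^{-1}$ and
$\|\nabla w_0\|_2+\nd{\partial_tw_0}\ls1$. Let $\Pi_h$ be the spectral
projector of the Dirichlet operator $-\Delta$ on $[0,1/h]$. We write
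$$\delta_h=(1-\Pi_h)\big(w_0(t+h)-w_0(t)\big)
+\int_t^{t+h}\big(\Pi_h\partial_tw_0+\psi\,\partial_tG\big).$$
As $h\le\la^2$ on $[t_0,t_h+h]$, this gives
$$\frac{A(h)}{h^2}\ls\int_{t_0}^T\mathbf 1_{h\le\la^2}
\Big(h^{-2}\|(1-\Pi_h)w_0\|_2^2+\|\Pi_h\partial_tw_0\|_2^2+\la^{-2}\Big)dt.$$
By the spectral theorem,
$$\int_0^\infty\|(1-\Pi_h)f\|_2^2\,\frac{dh}{h^2}=\|\nabla f\|_2^2,\qquad
\int_0^{\la^2}\|\Pi_hf\|_2^2\,dh\le2\nd f^2 .$$
Hence $\int_0A(h)h^{-2}dh\ls\tau_0$, and the claim is proved.

\smallskip\noindent\emph{Step 5: conclusion.}
Let $h\to0$ along the sequence \eqref{good}. We integrate \eqref{flux}
over $[t_0,t_h]$, using \eqref{clock} and \eqref{smooth}, and apply
\eqref{Wh} at both ends. At the fixed time $t_0$, we have
$\|\nabla\delta_s(t_0)\|_2\to0$ as $s\to0$, by continuity in $H^1$.
Therefore
\begin{equation}\label{avg}
\frac1h\int_0^h\|\nabla\delta_s(t_h)\|_2^2\,ds\ls\tau_0+\eta+o(1).
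\end{equation}
At time $t=t_h$, put
$$f=v-\psi e^{i\phi}\hat G\in H^1_0(\Omega),\qquad
Z=w-f=\psi e^{i\phi}\hat G-G .$$
Then $\|f\|_2^2\ls D+\la^3=o(h)$ and $\|\nabla f\|_2\ls1$. By \eqref{phi}
and $\|\hat G-G\|_2\ls\la$, we also have $\|\Delta Z\|_2\ls\la^{-1}$.
Testing \eqref{eqv} against $f$ on $[t,t+h]$ gives
$$\frac1h\scp{i\delta_h}f=\frac1h\int_0^h\scp{\nabla w(t+s)}{\nabla f}\,ds
+O(\la^{-1}\|f\|_2).$$
Now $w(t+s)=f+Z+\delta_s-(G_+-G)$ and $\la^{-1}\ls h^{-1/2}$. Hence
$$\|\nabla f\|_2^2\ls h^{-1/2}\|f\|_2+\eta
+\frac1h\int_0^h\|\nabla\delta_s\|_2\,ds\ls(\tau_0+\eta)^{1/2}+o(1).$$
By \eqref{phi} and \eqref{fine},
$\cE(t_h)\ls\nl f^2+\la\ls(\tau_0+\eta)^{1/2}+o(1)$. Since $\tau_0$ and
$\eta$ are arbitrarily small, the proposition follows.
\end{proof}

\subsection{The exact rate}

\begin{prop}\label{poly}
There is $\bp$ such that $\|u(t)-\psi S_\bp(t)\|_{H^1}=O(\tau^n)$ for every
$n$.
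\end{prop}

\begin{proof}
By \eqref{odes}, $\xi$ has a limit $\xi_0$ at $T$, and $H$ has a limit
$H_*\ge0$, with $|H-H_*|\ls\int_t^T\cE_k$. In this proof a bar denotes the
supremum over $[t,T)$.

Suppose that $H_*=0$. Then \eqref{odes} gives
$\cE_k+q^2\ls\tau\overline{\cE_k}+\la^k$, so that
$\cE_k+q^2\ls\overline\la^{\,k}$. Integrating $\ell'$ from $T$, we get
$\overline\la\ls\tau\overline\la^{\,k/2}$, which is absurd. So
$q_*=\sqrt{8H_*}$ is positive. By Proposition \ref{key} there are times
$t_n\to T$ with $|q(t_n)|\to q_*$.

Let $t_1$ be close to $T$, and let $I\subset[t_1,T)$ be an interval on
which $|q|\ge q_*/2$. On $I$, the function $\ell$ is monotone and
$|\ell'|\ge q_*/4$. Hence
$$\int_I\Lambda\,dt\ls\int_0^{C(T-t_1)}\log(1/\ell)\,d\ell .$$
By \eqref{mono}, $q$ can decrease on $I$ only by an amount that tends to
$0$ as $t_1\to T$.

If $q(t_n)>0$ for some large $n$, a continuity argument gives
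$q\ge q_*/2$ on $[t_n,T)$, which contradicts $\ell\to0$. So
$q(t_n)\to-q_*$. The same argument, backward from $t_n$, gives
$q\le-q_*/2$ on $[t_1,T)$. Thus $\la\approx\ell\approx\tau$. Integrating
\eqref{mono} between $t$ and $t_n$, and letting $n\to\infty$, we obtain
$$q(t)\le-q_*+C\tau|\log\tau|\,\overline{\cE_k}.$$
Inserting this in the last formula of \eqref{odes} gives
$\cE_k\ls\tau|\log\tau|\,\overline{\cE_k}+\tau^k$. Therefore
$\cE_k\ls\tau^k$.

It remains to identify the parameters. By \eqref{odes},
$$\xi=\xi_0+O(\tau^k),\quad z=-2\tau\xi_0+O(\tau^k),\quad
q=-q_*+O(\tau^k),\quad\ell=q_*\tau+O(\tau^{k+1}).$$
So $\kappa=q/2\ell=-1/2\tau+O(\tau^{k-1})$, and
$\nabla\phi=-x/2\tau+O(\tau^{k-1})$ for $|x-z|\le R$. Moreover
$\|\rho-|\hat G|^2\|_1\ls\sqrt D\ls\tau^{k/2+1}$. By the definitions of $z$
and $V$, the center of $\hat G$ is $z+O(\tau^{k/2})$ and its scale is
$\mu\tau+O(\tau^{k/2})$, where $\mu=q_*/\||x|Q\|_2$. With
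$U=\psi S_{(\mu,\xi_0,0)}$, \eqref{fine} now gives
$$\|u-e^{i\gamma(t)}U\|_{H^1}\ls\tau^{k/2-2}$$
for some real $\gamma(t)$. The function $U$ solves $(S_\Omega)$ up to an
error $O(e^{-c/\tau})$ in $L^2$, and $\|u\|_6^3+\|U\|_6^3\ls\tau^{-2}$.
Hence
$$\frac d{dt}\int u\bar U=i\int(|u|^2-|U|^2)u\bar U+O(e^{-c/\tau})
=O(\tau^{k/2-4}).$$
So $e^{i\gamma}=e^{i\theta_0}+O(\tau^{k/2-3})$ for some $\theta_0$, and
$\|u-\psi S_\bp\|_{H^1}\ls\tau^{k/2-4}$ with $\bp=(\mu,\xi_0,\theta_0)$.

Finally, $\|S_\bp-S_{\bp'}\|_2\to0$ forces $\bp=\bp'$: the moduli determine
$\mu$ and $\xi_0$, and then $\theta_0$ is determined. So $\bp$ is unique
and does not depend on $k$, which was arbitrary.
\end{proof}

The formula for $E(u)$ in Theorem \ref{main} is the relation
$H_*=q_*^2/8$.

\section{The profile and its uniqueness}

Fix $T$, $x_0\in\Omega$ and $\bp$, and let $U=\psi S_\bp$. Let
$\mathcal U(t,t')$ be the real-linear propagator, from time $t'$ to time
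$t$, of the Dirichlet problem
\begin{equation}\label{lin}
i\partial_t\zeta+\Delta\zeta+2|U|^2\zeta+U^2\bar\zeta=0 .
\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{flow}
There are $N\ge2$ and $t_1<T$ such that
$\|\mathcal U(t,t')\|_{L^2\to L^2}\ls(T-t')^{-N}$ for $t_1\le t\le t'<T$.
\end{lemma}

If $u$ solves $(S_\Omega)$, then $\epsilon=u-U$ solves \eqref{lin} with the
source $\mathcal N(\epsilon)+O_{L^2}(e^{-c/\tau})$, where
$\mathcal N(\epsilon)=-2U|\epsilon|^2-\bar U\epsilon^2-|\epsilon|^2\epsilon$.

\subsection{Exponential decay of the remainder}

\begin{lemma}\label{boot}
Let $t_1\le t_2<T'\le T$, and let $u$ be a solution on $[t_2,T')$. Suppose
that $\|\epsilon\|_{H^1}\le\tau^{N+1}$ on this interval, and that
$\|\epsilon\|_{H^1}\to0$ as $t\to T'$. Then
$\|\epsilon\|_{H^1}\le Ce^{-c/\tau}$, with $c,C$ independent of $u$, $t_2$
and $T'$.
\end{lemma}

\begin{proof}
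We have
$$\|\mathcal N(\epsilon)\|_2\ls\big(\tau^{-1}\|\nabla\epsilon\|_2
+\|\nabla\epsilon\|_2^2\big)\|\epsilon\|_2\ls\tau^N\|\epsilon\|_2 .$$
Write Duhamel's formula between $t$ and $t'$, and let $t'\to T'$. The term
at $t'$ tends to $0$ by Lemma \ref{flow}. After decreasing $c$, we get
$$\|\epsilon(t)\|_2\ls e^{-c/\tau}+\int_t^{T'}\|\epsilon\|_2 ,$$
so $\|\epsilon\|_2\ls e^{-c/\tau}$ by Gronwall's lemma. Next,
$$E(u)=E(U)+\tfrac12\|\nabla\epsilon\|_2^2+O(\tau^{-2}\|\epsilon\|_2),
\qquad E(U)=E(S_\bp)+O(e^{-c/\tau}).$$
Both $E(u)$ and $E(S_\bp)$ are constant. Letting $t\to T'$ first, we see
that $|E(u)-E(U(t))|\ls e^{-c/\tau}$ on $[t_2,T')$. The bound on
$\nabla\epsilon$ follows.
\end{proof}

Together with Proposition \ref{poly}, this proves Theorem \ref{main} i).

\subsection{Existence and uniqueness}
Let $T_n\to T$ with $T_n<T$, and let $u_n$ be the solution with
$u_n(T_n)=U(T_n)$. Increase $t_1$ so that $Ce^{-c/\tau}\le\tau^{N+1}/2$ on
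$[t_1,T)$. By Lemma \ref{boot} and a continuity argument, $u_n$ exists on
$[t_1,T_n]$ and satisfies \eqref{expo} uniformly in $n$. A subsequence
converges weakly in $H^1_0$, and strongly in $L^4_{\rm loc}$, at each time.
The limit is a solution on $[t_1,T)$ that satisfies \eqref{expo}. It is
continuous in $H^1_0$ by the uniqueness in the Cauchy problem, and its mass
is $\lim\|U\|_2^2=M$.

Now let $u_1,u_2$ be two solutions such that $\epsilon_m=u_m-U$ tends to
$0$ in $L^2$. They have mass $M$ and blow up at $(T,x_0)$, so by part i)
they both satisfy \eqref{expo} with the same $\bp$. Their difference
$\zeta$ solves \eqref{lin} with a source bounded by $B|\zeta|$, where
$$B=C\big(|U|(|\epsilon_1|+|\epsilon_2|)+|\epsilon_1|^2+|\epsilon_2|^2\big).$$
For every $n\ge4$ we have $\|B\|_n\ls n\,e^{-c/\tau}$ and
$\|\zeta\|_{2n/(n-2)}\ls\|\zeta\|_2^{1-2/n}$. Duhamel's formula and Lemma
\ref{flow} give
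$$\|\zeta(t)\|_2\le Cn\int_t^T\|\zeta\|_2^{1-2/n},$$
with $C$ independent of $n$. Hence $\|\zeta(t)\|_2\le(2C\tau)^{n/2}$.
Letting $n\to\infty$, we find $\zeta=0$ near $T$, and so $u_1=u_2$. This
proves Theorem \ref{main} ii).

\section{Blow-up at a boundary point}

We take $x_0=0\in\partial\Omega$ and return to the decomposition
\eqref{crude}.

\subsection{A logarithmic lower bound}
Outside $\Omega$ we have $w=-G$. The density assumption therefore gives
$$\la^2\gtrsim\|w\|_2^2\ge\int_{B(0,\la)\setminus\Omega}|G|^2
\gtrsim Q\Big(1+\frac{|y|}\la\Big)^2,$$
where $Q$ is viewed as a function of the radius. Hence
$|y|\ge(1-o(1))\la\log(1/\la)$. By Lemma \ref{conc},
$$(1-o(1))\,\la\,|\log\tau|\le\sqrt{8E/M}\;\tau .$$
Since $\la\|\nabla u\|_2\to\sqrt M$, this proves Theorem \ref{main} iii).

\subsection{Proof of Theorem \ref{obst}}
Suppose that $u$ blows up at $0$. For a constant $R\ge1$, let
$a=R^2\Psi(x/R)$, and put
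$$g_R=\int|\nabla a|^2\rho,\qquad p_R=\int\nabla a\cdot j .$$
The function $|\nabla a|^2$ is bounded, vanishes at $0$, and its gradient
is at most $2|\nabla a|$. So $g_R\to0$ as $t\to T$, and \eqref{CS} and
\eqref{mass} give $|g_R'|\le2\sqrt{8Eg_R}$. Hence $g_R\le8E\tau^2$, and
$p_R\to0$ by \eqref{CS}.

For $f\in C(I,H^2\cap H^1_0)$, identity \eqref{vir} holds with this weight
and the additional term
$-\int_{\partial\Omega}|\partial_\nu f|^2\,\partial_\nu a$, which is
nonnegative by assumption. We apply it to $f=(1-\eps\Delta)^{-1}u$, drop
the boundary term, integrate in time and let $\eps\to0$. This gives
$$-p_R(t)\ge4E\tau-C\int_t^T\int_{|x|\ge R}(|\nabla u|^2+\rho+\rho^2).$$
By \eqref{crude}, the inner integral is bounded uniformly in time and in
$R$. So the last term tends to $0$ as $R\to\infty$, by dominated
convergence. For fixed $t$, \eqref{phase} now gives
$$E(e^{ia/2\tau}u)=E+\frac{p_R}{2\tau}+\frac{g_R}{8\tau^2}\le o(1)
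\qquad(R\to\infty).$$
The $L^4$ norm of $e^{ia/2\tau}u$ does not depend on $R$. Passing to the
weak limit in $H^1$, we find that $e^{i|x|^2/4\tau}u(t)$ has mass $M$ and
nonpositive energy. It thus belongs to $\cQ$ and vanishes nowhere. This is
impossible, since $u=0$ outside $\Omega$.\qed

\section{Appendix}

Let $L_+=-\Delta+1-3Q^2$, $L_-=-\Delta+1-Q^2$,
$L\eps=L_+\Re\eps+iL_-\Im\eps$ and $Q_1=Q+x\cdot\nabla Q$. We use the
following facts from \cite{We85,Kw,CGNT}. The operator $L_-$ is
nonnegative, with kernel $\R Q$. The operator $L_+$ is nonnegative on
$Q^\perp$, and its kernel is spanned by $\partial_1Q,\partial_2Q$. Finally,
$$L_+Q_1=-2Q,\qquad L_-(|x|^2Q)=-4Q_1,\qquad L_-(xQ)=-2\nabla Q,\qquad
L_+Q_2=|x|^2Q,$$
for a smooth radial function $Q_2$ that decays exponentially.

Thus the form $\scp{L\eps}\eps$ is nonnegative on $\{\scp\eps Q=0\}$, with
null space $N_0=\mathrm{span}(iQ,Q_1,\partial_1Q,\partial_2Q)$. It is a
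compact perturbation of $\|\eps\|_{H^1}^2$. Consequently, if a finite
family $(\Phi_m)$ in $L^2$ contains $Q$, and if no nonzero element of $N_0$
is orthogonal to all the $\Phi_m$, then
\begin{equation}\label{pos}
\scp{L\eps}\eps\ge c\|\eps\|_{H^1}^2-C\sum_m\scp\eps{\Phi_m}^2 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{coer}]
The function $G$ is close to $G_0$, so by the symmetries we may assume that
$G=Q$ and $\la\approx1$. Then $\eps=f-Q$ is small in $H^1$ and orthogonal
to $N_0$. With $\sigma=M-\|f\|_2^2$,
$$2E(f)=\sigma+\scp{L\eps}\eps+O(\|\eps\|_{H^1}^3),\qquad
2\scp\eps Q=-\sigma-\|\eps\|_2^2 .$$
Since $\sigma\ge0$ is small, the result follows from \eqref{pos}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flow}]
Here we set
$$\la=\mu\tau,\qquad s=\frac1{\mu^2\tau},\qquad
X=\frac{x-x_0+2\tau\xi_0}\la .$$
For a solution $\zeta\in C(I,H^1_0)$ of \eqref{lin}, let
$$\mathcal F=\nl\zeta^2-\int\big(2|U|^2|\zeta|^2+\Re(\bar U^2\zeta^2)\big).$$
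As $ds/dt=\la^{-2}$, the equation of $e^{-is}\zeta$ is Hamiltonian, with
Hamiltonian $\mathcal F/2$. So $\mathcal F'$ involves only the time
derivatives of the coefficients $\la^{-2}$, $|U|^2$ and $(e^{-is}U)^2$. (One
checks this for data in the domain of $\Delta$, and concludes by density.)
These derivatives are $O(\tau^{-3})$ in $L^\infty$, whence
$$|\mathcal F'|\ls\tau^{-1}\nl\zeta^2 .$$

Let $Y_1,\dots,Y_8$ be the functions $iQ$, $Q_1$, $i|x|^2Q$, $Q_2$,
$\partial_mQ$, $ix_mQ$ $(m=1,2)$. Their real span is invariant under
$-iL$, and $(-iL)^4=0$ on it. So the solution $Y_m(s)$ of
$i\partial_sY=LY$ with $Y_m(0)=Y_m$ is a polynomial of degree at most $3$
in $s$. The symmetry that sends $e^{is}Q$ to $S_\bp$ is linear. Hence
$$Z_m=\frac{S_\bp}{|S_\bp|}\,\la^{-1}\,Y_m(s)(X)$$
solves the equation linearized at $S_\bp$ on $\R^2$, and $\psi Z_m$ solves
\eqref{lin} up to $O(e^{-c/\tau})$ in $L^2$. The form
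$\scp{i\zeta_1}{\zeta_2}$ is conserved by \eqref{lin}. The numbers
$d_m=\scp{i\zeta}{\psi Z_m}$ therefore satisfy
$$|d_m'|\ls e^{-c/\tau}\|\zeta\|_2 .$$

Let $\vartheta(t)$ be the phase of $S_\bp$ at $X=0$, so that
$S_\bp/|S_\bp|=e^{i\vartheta}\big(1+O(\tau(1+|X|^2))\big)$. Write
$\zeta=e^{i\vartheta}\la^{-1}\eps(X)$. Each $Y_m$ is a combination of the
$Y_n(s)$ with coefficients $O(s^3)$. So
$$\la^2\mathcal F=\scp{L\eps}\eps+O(\tau\|\eps\|_2^2),\qquad
|\scp{i\eps}{Y_m}|\ls\tau^{-3}|d|+\tau\|\eps\|_2 .$$
Inequality \eqref{pos} applies to the family $(-iY_m)$, because
$\scp{Q_1}{|x|^2Q}=-2\scp Q{Q_2}$ and $\scp{\partial_mQ}{x_mQ}$ are
nonzero. Thus, for $C$ large and $t$ close to $T$, the quantity
$\mathcal G=\mathcal F+C\tau^{-8}|d|^2$ satisfies
$$\nl\zeta^2+\tau^{-8}|d|^2\ls\mathcal G\ls\tau^{-14}\|\zeta\|_{H^1}^2,
\qquad|\mathcal G'|\ls\tau^{-1}\mathcal G .$$
By Gronwall's lemma, for $t\le t'$ both $\mathcal U(t,t')$ and
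$\mathcal U(t',t)$ are bounded on $H^1_0$ by $C(T-t')^{-N}$, for some $N$.
Since $\scp{i\zeta_1}{\zeta_2}$ is conserved, the bound for
$\mathcal U(t',t)$ on $H^1_0$ gives the same bound for $\mathcal U(t,t')$
on $H^{-1}$. Interpolation gives the bound on $L^2$.
\end{proof}

\end{document}
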